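\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

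\begin{document}

\title{Counterexamples to the (unstable) Gromov-Lawson-Rosenberg conjecture
with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $p$ and every $n\ge5$ we construct a closed spin $n$-manifold
whose fundamental group is a finite $p$-group, whose index vanishes, and which
has no metric of positive scalar curvature. The Gromov-Lawson-Rosenberg
conjecture is therefore false for finite groups. The obstruction is a Margulis
lemma for positive scalar curvature. Its proof uses the spectral Urysohn width
theorem from a recent preprint of OpenAI.
\end{abstract}

\section{Obstructions to positive scalar curvature}

\begin{definition}
A closed manifold is \emph{psc} if it carries a metric of positive scalar
curvature. Throughout, $p$ is a fixed prime. The \emph{rank} of a finite group
is the largest $k$ such that one of its subgroups maps onto $(\Z/p)^k$.
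\end{definition}

A closed spin manifold $M^n$ with a map to $B\pi$ has an index
$\ind(M)\in KO_n(C^*_{red}\pi)$. It is a bordism invariant, additive and
multiplicative, and it vanishes if $M$ is psc \cite{Ro86}. The (unstable)
Gromov-Lawson-Rosenberg conjecture asserts the converse for $\pi=\pi_1(M)$ and
$n\ge5$. This is true for $\pi=1$ \cite{Sto} and for finite groups with
periodic cohomology \cite{BGS}; see \cite{Han} for abelian groups of odd order.

Schick \cite{Sch} disproved the conjecture for $\pi=\Z^4\times\Z/3$. Later
counterexamples have torsion free \cite{DSS} or crystallographic \cite{BV}
fundamental group, and the obstruction behind them is now available in all
dimensions \cite{Jia}. It needs classes in $H^1(\pi;\Z)$. It therefore says
nothing about finite groups, the class for which the conjecture was originally
formulated \cite{Ro91}. The recent general obstructions do not reach this case
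either. For finite $\pi$, rational inessentiality \cite{OA1} is automatic, and
the integral vanishing theorem of \cite{MWXYZ} reduces to the vanishing of the
index. To our knowledge the case of finite groups has remained open.

\begin{theorem}\label{main}
For every prime $p$ and every $n\ge5$ there is a closed connected spin manifold
$M^n$ such that $\pi=\pi_1(M)$ is a finite $p$-group, $\ind(M)=0$, and $M$ is
not psc. In fact, no oriented psc manifold represents the image of $[M]$ in
$H_n(B\pi;\Z/p)$.
\end{theorem}

The new obstruction is the following. Given a principal $G$-bundle
$\tilde M\to M$ with $G$ finite, we call the image of $\pi_1(U)$ in $G$ the
\emph{holonomy} of the connected open set $U\subset M$. It is defined up to
conjugation.

\begin{theorem}\label{cover}
For $n\ge4$ there is a number $r=r(n,p)$ with the following property. Let $M^n$
be psc, $G$ any finite group and $\tilde M\to M$ a principal $G$-bundle. Then
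$M$ has a cover of multiplicity at most $n-1$ by connected open sets whose
holonomy has rank at most $r$.
\end{theorem}

This is proved in Sections \ref{stretch}--\ref{limit}. Apart from standard
results, the proof has one external input, which we quote from a preprint.

\begin{theorem}[{\cite[Theorem 1.1]{OA2}}]\label{width}
For $n\ge4$ there is a constant $C_n$ such that every complete connected
Riemannian $n$-manifold without boundary which satisfies $-4\Delta+\scal\ge1$
as quadratic forms has a continuous map to a simplicial complex of dimension at
most $n-2$ with all fibers of diameter at most $C_n$.
\end{theorem}

Theorem \ref{cover} has a consequence in cohomology.

\begin{definition}
Let $x\in H^2(Q;\Z/p)$ be the class of a central extension
$\Z/p\to\tilde Q\to Q$. We call $x$ \emph{cyclically split} if there is a set
theoretic section $s\colon Q\to\tilde Q$ which commutes with conjugation and is
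a homomorphism on each cyclic subgroup.
\end{definition}

\begin{corollary}\label{cohom}
Let $x\in H^2(Q;\Z/p)$ be cyclically split, $n\ge4$ and $2k\ge n-1$. Let $G$ be
finite, and let $\rho_1,\dots,\rho_k\colon G\to Q$ be homomorphisms which send
every subgroup of rank at most $r(n,p)$ to a cyclic group. If $M^n$ is psc,
then every $f\colon M\to BG$ satisfies
$f^*(\rho_1^*x\cup\dots\cup\rho_k^*x)=0$.
\end{corollary}
\begin{proof}
Let $(U_\alpha)$ be the cover of Theorem \ref{cover}. Over $U_\alpha$, the
$Q$-bundle defined by $\rho_i$ has cyclic holonomy. Composing the holonomy with
$s$ lifts it to a $\tilde Q$-bundle. Since $s$ commutes with conjugation, the
isomorphism class of this lift does not depend on base points. Hence the lifts
are isomorphic over every component of $U_\alpha\cap U_\beta$. Choose
isomorphisms. Their composites over the triple intersections form a \v Cech
cocycle, with values in the constant sheaf $\Z/p$, which represents
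$f^*\rho_i^*x$. The product of the $k$ classes thus comes from the \v Cech
cohomology of $(U_\alpha)$ in degree $2k$. This group is zero, because any
$2k+1$ distinct sets of the cover have empty intersection.
\end{proof}

\section{The Counterexample}

Let $\Sigma$ be the oriented surface of genus two and $\Gamma=\pi_1(\Sigma)$.
We need two finite quotients of $\Gamma$.

\begin{lemma}\label{Q}
There are a finite $p$-group $Q$, a surjection $\Gamma\to Q$, and a cyclically
split class $x\in H^2(Q;\Z/p)$ which is nonzero on $[\Sigma]$.
\end{lemma}
\begin{proof}
Let $F$ be free on $a_1,\dots,a_4$. Put $F_2=F^p[F,F]$, $F_3=F_2^p[F_2,F]$,
$\tilde Q=F/F_3$ and $V=F/F_2=(\Z/p)^4$. Write $\bar y$ for the image of $y$ in
$V$. The central subgroup $Z=F_2/F_3$ is a $\Z/p$-vector space. Commutators
span a copy of $\Lambda^2V$ in it, and $Z/\Lambda^2V\cong V$ by
$y^p\mapsto\bar y$. Put $z=[a_1,a_2][a_3,a_4]$ and
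$Q=\tilde Q/\langle z\rangle$. The class $x$ of this extension is nonzero on
$[\Sigma]$, since the surface relator lifts to $z$.

Conjugations, and powers with exponent prime to $p$, act on $\tilde Q-Z$. The
orbit of $y$ meets $yZ$ in $y\cdot(\langle y^p\rangle+\bar y\wedge V)$. The
subspace in parentheses does not contain $z$, because $z$ is an indecomposable
element of $\Lambda^2V$. So every orbit injects into $Q$, and we can choose $s$
equivariantly outside $Z/\langle z\rangle$. On $Z/\langle z\rangle$ we define
$s$ by lifting each line linearly. If the line is generated by the image of
some $y^p$, we take the lift $\langle y^p\rangle$. This is unambiguous, since
$y^p$ is determined by its image in $Z/\Lambda^2V$. Then $s$ commutes with
conjugation and with all powers.
\end{proof}

\begin{lemma}\label{P}
For every $r$, the map $\Gamma\to Q$ factors through a finite $p$-group $P$ in
which every subgroup of rank at most $r$ has cyclic image in $Q$.
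\end{lemma}
\begin{proof}
Let $\hat\Gamma$ be the pro-$p$ completion. Its open subgroups are completions
$\hat U$ of surface groups $U$ of genus at least two, so they need at least
four generators. The map $H^2(\hat U;\Z/p)\to H^2(U;\Z/p)$ is injective, since
a splitting over $U$ of a central extension extends to $\hat U$. Hence
restriction from $\hat U$ to a proper open subgroup is zero on $H^2$.

Suppose $u,v\in\hat\Gamma$ generate a noncyclic subgroup of $Q$, and let $H$ be
the closed subgroup they generate. It is not open. Therefore
$H^2(H;\Z/p)=\varinjlim_{\hat U\supset H}H^2(\hat U;\Z/p)=0$, and $H$ is a free
pro-$p$ group on two generators \cite[I.4.2]{Ser}. By Schreier's formula an
open subgroup of $H$ maps onto $(\Z/p)^{r+1}$. So the image of $H$ in every
sufficiently large finite quotient of $\hat\Gamma$ has rank greater than $r$.
For a fixed quotient this is an open condition on $(u,v)$, and the pairs under
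consideration form a compact set. Hence one quotient $P$ works for all pairs.
Finally, every noncyclic finite $p$-group has a noncyclic subgroup with two
generators.
\end{proof}

\begin{example}
Take $P$ for $r=r(n,p)$, and put $k=\lfloor n/2\rfloor\ge2$. Let
\[
X=\Sigma^k,\ \pi=P^k\quad(n\text{ even}),\qquad
X=\Sigma^k\times S^1,\ \pi=P^k\times\Z/p\quad(n\text{ odd}).
\]
Give $X$ a product spin structure and the product map to $B\pi$, which is onto
on $\pi_1$. Surgery on circles gives a spin bordant map $u\colon M\to B\pi$
which is an isomorphism on $\pi_1$.
\end{example}

\begin{proof}[Proof of Theorem \ref{main}]
The class of $\Sigma\times\Sigma$ in $\Omega_4^{spin}(B(P\times P))$ is
torsion, because $P$ is finite and the signature is zero. The group
$KO_4(\R[P\times P])$ is a sum of copies of $KO_4(\R)$, $KO_4(\C)$ and
$KO_4(\mathbb H)$, so it is torsion free. Thus $\Sigma\times\Sigma$ has index
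zero, and $\ind(M)=\ind(X)=0$ by multiplicativity.

Let $\rho_i\colon\pi\to Q$ be induced by the $i$-th factor $P$, and put
$c=\rho_1^*x\cup\dots\cup\rho_k^*x$. For odd $n$, multiply $c$ by the generator
of $H^1(\Z/p;\Z/p)$. By Lemma \ref{Q}, $c$ is nonzero on $u_*[M]$. By Lemma
\ref{P} and Corollary \ref{cohom}, $c$ is zero on every class represented by a
psc manifold.
\end{proof}

The universal cover of $M$ has index zero, so it is psc by \cite{Sto}. For odd
$p$, the psc property thus fails to descend along a cover of odd degree. Taking
the connected sum of $M$ with a simply connected nonspin manifold gives a
manifold with finite fundamental group and nonspin universal cover which is not
psc.

Our groups are not abelian, and we have not estimated their order. The argument
does not decide whether the toral class $T^n\to B(\Z/p)^n$, $p$ odd, has a psc
representative. The conjecture may still hold for finite abelian groups.

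\section{Stretching the metric}\label{stretch}

From now on $M^n$ is closed and connected, and $\tilde M\to M$ is a principal
$G$-bundle. Let $r=r(n,p)$ be the constant of Proposition \ref{rank} below. We
call a subgroup of $G$ \emph{large} if its rank exceeds $r$. We will enlarge a
psc metric until no ball of a prescribed radius has large holonomy.

For a metric $g$ and a smooth measure $m=e^{-V}\vol_g$ put
\[
R(g,m)=\scal_g+2\Delta V-|dV|^2,\qquad \Ric_m=\Ric+\nabla^2V .
\]
Let $\dv_m$ be the divergence with respect to $m$, and $\Delta_m=\dv_m\nabla$.
For $w>0$ one has $R(g,w^2m)=R(g,m)-4\Delta_mw/w$. Hence, for a function $Z$,
the lowest eigenvalue of $-4\Delta+\scal-Z$ is the infimum of
$\int(R(g,m)-Z)\,dm$ over probability measures $m$. It is at least
$\min(R(g,m)-Z)$ for every $m$, and the first eigenfunction gives an $m$ for
which it equals $R(g,m)-Z$ everywhere.

\begin{lemma}\label{graph}
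Let $L>0$, $f\in C^\infty(M)$, and let $I\ni0$ be an open interval. Let
$h(x,u)$ be smooth for $u-f(x)\in I$, with $h_u>0$ and $h(x,\cdot)$ onto $\R$.
Then there is a smooth $u$ such that
\[
\dv_m\xi=h(x,u),\qquad\text{where }\xi=\nabla u/\sqrt{L^2+|du|^2}.
\]
Put $g'=g+L^{-2}du^2$ and $A=\nabla^2u/\sqrt{L^2+|du|^2}$. Then
$|du|_{g'}=L|\xi|\le L$ and
\begin{equation}\label{gain}
R(g',m)\ge R(g,m)+h^2+|A|_{g'}^2+2Lh_u|\xi|^2-2|\xi|\,|d_xh| .
\end{equation}
The sum of the last two terms is at least $-|d_xh|^2/(2Lh_u)$.
\end{lemma}
\begin{proof}
For any $u$, the graph of $u/L$ in $M\times\R$ has induced metric $g'$, second
fundamental form $A$, and a unit normal with horizontal part $\xi$. Put
$W=(1+|du|^2/L^2)^{1/2}$ and $H=\dv_m\xi$. Varying the weighted mean curvature
$H$ by vertical translation gives
\[
\xi(H)=-W\bigl(\Delta_{g'}W^{-1}-\langle dV,dW^{-1}\rangle_{g'}\bigr)
-|A|_{g'}^2-\Ric_m(\xi,\xi).
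\]
Since $m=e^{-V-\log W}\vol_{g'}$, this and the Gauss equation give
\[
R(g',m)=R(g,m)+H^2+|A|_{g'}^2+2\xi(H)+|d\log W|_{g'}^2 .
\]
For $H=h(x,u)$ we get \eqref{gain}, because $\xi(u)\ge L|\xi|^2$.

For existence, apply the continuity method to $H=h(x,u)+(1-t)h_0(x)$, with
$h_0$ chosen so that $u=f$ is a solution for $t=0$. At the extrema of $u-f$ the
maximum principle bounds $h$, so $u-f$ stays in a compact subset of $I$. At a
maximum of $W$ the first formula bounds $\xi(H)$ from above, and hence bounds
$|du|$. The equation is then uniformly elliptic, which gives all higher
estimates \cite[Chapter 13]{GT}. Its linearization is invertible since $h_u>0$.
\end{proof}

\begin{lemma}\label{linear}
Let $B$ be a smooth symmetric tensor with $0\le B\le\frac12g^{-1}$, and define
$g'\ge g$ by $g'^{-1}=g^{-1}-B$. For $w>0$ and $m'=w^2m$,
\[
\int R(g',m')\,dm'\ge\int|dw|^2dm+\int\bigl(R(g,m)-Z_B\bigr)\,dm',
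\]
where $Z_B=\langle\Ric_m,B\rangle+C|\nabla B|^2+|\dv_mB|^2$ and $C=C(n)$.
\end{lemma}
\begin{proof}
Let $T$ be the difference of the two Levi-Civita connections, so that
$|T|\le C|\nabla B|$. The tensors $\Ric_{m'}$ of $g'$ and of $g$ differ by
$\dv_{m'}T$ plus a term quadratic in $T$. Moreover
$\int R(g',m')\,dm'=\int\tr_{g'}\Ric^{g'}_{m'}\,dm'$. Integration by parts
therefore gives
\[
\int R(g',m')\,dm'\ge
\int\bigl(R(g,m')-\langle\Ric_{m'},B\rangle-C|\nabla B|^2\bigr)\,dm' .
\]
Insert $\Ric_{m'}=\Ric_m-2\nabla^2\log w$ and integrate by parts again. The
terms containing $dw$ are
$4|dw|^2-4B(dw,dw)-2w\,dw(\dv_mB)\ge|dw|^2-w^2|\dv_mB|^2$.
\end{proof}

\begin{definition}
For $v\in\R[G]^N$ and $H\le G$ put $D_H(v)=\sum_{\gamma\in H}|\gamma v-v|^2$. A
smooth equivariant map $\phi\colon\tilde M\to\R[G]^N$, with $N$ arbitrary, is
\emph{admissible} if $|\phi|\le2$ and $D_H(\phi)\ge1$ everywhere for all large
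$H$. Fix a metric $g_0$ on $M$. For $a\ge0$ let $\beta(a)$ be the supremum of
the lowest eigenvalue of
\[
-4\Delta_g+\scal_g-a|d\phi|_g^2
\]
on $M$, taken over all $g\ge g_0$ and all admissible $\phi$.
\end{definition}

If $\phi$ and $\phi'$ are admissible and $0\le t\le1$, then so is the
\emph{mixture} $(\sqrt t\,\phi,\sqrt{1-t}\,\phi')$. Choose functions
$\zeta_\alpha$ with $\sum\zeta_\alpha^2=1$, supported in evenly covered sets.
Their lifts to the sheets are the coordinates of an admissible map $\phi_0$
with $|\phi_0|=1$. The main point, proved in Section \ref{limit}, is that the
term $a|d\phi|^2$ costs nothing.

\begin{proposition}\label{const}
$\beta(a)=\beta(0)$ for all $a$.
\end{proposition}

\begin{proposition}\label{balls}
If $\beta(a)>4$ for all $a$, then for every $D\ge1$ there are $g$ and $m$ with
$R(g,m)\ge1$ such that no ball of radius $D$ has large holonomy.
\end{proposition}
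\begin{proof}
Constants $C$ depend only on $g_0$ and the bundle. In particular they do not
depend on $N$. We choose, in this order, $\eps_1$ small, $\eps$ small, $L$
large and $a$ large, and we put $\ell=\eps_1/D$. Start with $g\ge g_0$, $m$ and
an admissible $\phi=(\phi_1,\dots,\phi_N)$ such that
$R(g,m)\ge4+a|d\phi|^2$. We apply Lemma \ref{graph} finitely many times, each
time to the metric obtained so far. The measure stays fixed. The metrics
increase, so upper bounds for differentials persist.

\emph{Step 1: a Lipschitz map close to $\phi$.} Fix an isometric embedding
$\iota$ of the flat bundle $\tilde M\times_G\R[G]$ into a trivial bundle. Put
$\rho_i=(|\phi_i|^2+1/N)^{1/2}$, so that $\sum\rho_i^2\le5$. Let $\psi$ be odd,
smooth and convex on $[0,\infty)$, with $\psi'=L^{3/4}$ on $[0,\eps]$ and
$\psi'=L^2$ on $[2\eps,\infty)$. For each scalar component $f$ of each
$\iota\phi_i$, apply the lemma with $h=\rho_i\psi((u-f)/\rho_i)$. Since
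$|\psi(t)-t\psi'(t)|\le2\eps\psi'(t)$, we have
\[
\frac{|d_xh|^2}{2Lh_u}\le\frac{C\psi'}{L}\bigl(\rho_i^2+|d\phi_i|^2\bigr)
\le\tfrac12h^2+CL^{-1/4}\rho_i^2+CL|d\phi_i|^2 .
\]
Here we used that $h^2\ge\eps^2L^{3/2}\rho_i^2$ wherever $\psi'>L^{3/4}$. Also
$|h|\ge L^2(|u-f|-2\eps\rho_i)_+$. The vector $v$ of all solutions is
$L$-Lipschitz for the final metric, which dominates $L^{-2}\sum du^2$. Project
$v$ to the ball of radius $2$ and apply $\iota^*$. This gives an equivariant
$CL$-Lipschitz map $\phi'$ with $|\phi'|\le2$ and
$|\phi'-\phi|\le|v-\iota\phi|$.

\emph{Step 2: invariant coordinates.} Put
$\Theta(v)=\bigl(\sum_\gamma(\gamma v)^{\otimes j}\bigr)_{j\le2|G|}$. On the
ball of radius $2$ this invariant map is $C$-Lipschitz, and it separates
orbits. Two orbits span a space of dimension at most $2|G|$. By compactness,
their distance therefore tends to zero with $|\Theta(v)-\Theta(v')|$, uniformly
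in $N$. Apply the lemma, with $\ell$ in place of $L$ and $h=L^2(u-f)$, to each
component $f$ of $\Theta(\phi)$. The solutions form an $\ell$-Lipschitz map
$\mathbf u$, and the total loss in \eqref{gain} is at most
$CL^2\ell^{-1}|d\phi|^2$. For large $L$ and $a$ we now have
\[
R\ge3+\tfrac12L^4\bigl(|\phi'-\phi|-C\eps\bigr)_+^2
+L^4|\mathbf u-\Theta(\phi)|^2 .
\]
The function
\[
e=|\mathbf u-\Theta(\phi')|+\max_{H\text{ large}}\bigl(1-D_H(\phi')\bigr)_+
\]
on $M$ is $CL$-Lipschitz, and
$e\le|\mathbf u-\Theta(\phi)|+C|\phi'-\phi|$. So for small $\eps$ we have
$R\ge3+\eps_1^2L^4/C$ wherever $e\ge\eps_1$.

\emph{Step 3: the set where $e$ is not small.} Choose a smooth
$\chi\colon M\to[0,1]$ supported in $\{e>\eps_1\}$, equal to $1$ on
$\{e\ge3\eps_1\}$, with $|d\chi|\le CL/\eps_1$. Fix an embedding $y$ of $M$
into a Euclidean space. Apply the lemma, with $\ell$ in place of $L$, to each
component $f$ of $(\chi,\chi y)$, using $h=c\tan((u-f)/\eps_1)$ and
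$c=CL/\eps_1^2\ge2\sup|df|/\eps_1$. Then $h^2-2|d_xh|\ge-2c|df|/\eps_1$. The
loss is thus at most $CL^2/\eps_1^4$, and it occurs only where $e\ge\eps_1$.
For large $L$ the resulting metric has $R\ge1$.

Let $U$ be a ball of radius $D$ for this metric. On $U$, the maps $\mathbf u$
and $(\chi,\chi y)$ oscillate by at most $C\eps_1$. If $\chi=1$ somewhere on
$U$, then so does $y$, and $U$ is evenly covered. Otherwise $e<3\eps_1$ on $U$,
and $\Theta(\phi')$ oscillates by at most $8\eps_1$. Let $\tilde U$ be a
component of the preimage of $U$. Then $\phi'(\tilde U)$ is connected and close
to a single orbit, so its diameter tends to zero with $\eps_1$. The stabilizer
$H$ of $\tilde U$ therefore has $D_H(\phi')<1/2$ on $\tilde U$. Since $e<1/2$,
it is not large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
We may assume that $M$ is connected. Choose $g_0$ with $\scal>4$. By
Propositions \ref{const} and \ref{balls} there is a metric with
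$-4\Delta+\scal\ge1$ in which no ball of radius $C_n+1$ has large holonomy.
Take the map of Theorem \ref{width} and pull back the open vertex stars of a
fine subdivision. The preimages have diameter less than $C_n+1$ and
multiplicity at most $n-1$. Their components form the required cover.
\end{proof}

\section{A Margulis lemma for diffusions}

\begin{definition}
An \emph{$n$-dimensional diffusion} is a standard probability space $(Y,\mu)$
with a strongly local Dirichlet form $\E(u)=\int|\nabla u|^2d\mu$. Here
$1\in D(\E)$, the map $\nabla\colon D(\E)\to L^2(Y;\R^n)$ is linear and obeys
the chain rule, and the semigroup $P_t=e^{t\Delta}$ satisfies
\begin{equation}\label{BE}
|\nabla P_tu|\le P_t|\nabla u| .
\end{equation}
Actions of finite groups on $Y$ are required to be free and measure preserving,
with $\nabla(u\circ\gamma)=(\nabla u)\circ\gamma$.
\end{definition}

In this section constants depend only on $n$ and $p$, norms are $L^2$-norms,
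and pointwise statements hold almost everywhere. Let $p_t(x)$ be the transition
probabilities, and $\Var_tf=P_tf^2-(P_tf)^2$. We use the standard consequences
of \eqref{BE} \cite[Theorems 4.7.2 and 5.5.2]{BGL}:
\begin{gather}
2t|\nabla P_tf|^2\le\Var_tf\le2tP_t|\nabla f|^2,\label{poinc}\\
t|\nabla P_tf|^2\le(P_tf)^2\log(1/P_tf)\qquad(0\le f\le1).\label{logsob}
\end{gather}
Integrating the square of \eqref{BE} and letting $t\to0$ also gives
$\E(|\nabla u|)\le\|\Delta u\|^2$.

For a finite partition $\PP$ of $Y$ put $q_E=P_t1_E$ for $E\in\PP$, and define
the Fisher matrix
$\Pi_t(\PP)=2t\sum_E\nabla q_E\otimes\nabla q_E/q_E$. For $e\in\R^n$,
\begin{equation}\label{CR}
\langle\Pi_t(\PP)e,e\rangle=\sup_v\bigl(2e\cdot\nabla P_tv-\Var_tv/2t\bigr),
\end{equation}
where $v$ runs over the functions constant on the cells. So $\Pi_t(\PP)$
increases under refinement, and $\Pi_t(\PP)\le1$ by \eqref{poinc}. Applying
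\eqref{logsob} to unions of cells shows that the cells on which a given
coordinate of $\pm\sqrt t\,\nabla\log q_E$ exceeds $\lambda>0$ have
$\sum q_E\le e^{-\lambda^2}$. Hence
\begin{equation}\label{moment}
\sum_Eq_E|\nabla\log q_E|^8\le Ct^{-4}.
\end{equation}

Now let a finite group $G$ act. Choose partitions $\PP_1,\PP_2,\dots$, each
refining the preceding one, which generate the $\sigma$-algebra and whose cells
are freely permuted by $G$. Let $d_t(x,\gamma)\in[0,1]$ be the total variation
distance between $p_t(x)$ and $p_t(\gamma x)$. It is nonincreasing in $t$ and
subadditive in $\gamma$. It is the increasing limit of the same distances
computed on the partitions $\PP_j$.

\begin{lemma}\label{zeroone}
The limit $d_\infty$ takes only the values $0$ and $1$, and
\[
\int_0^\infty\min(d_t,1-d_t)^{1/2}\,dt/t\le C.
\]
The subgroup $H(x)=\{\gamma:d_\infty(x,\gamma)=0\}$ is constant along the
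diffusion.
\end{lemma}
\begin{proof}
Let $s\le t/2$, $0\le f\le1$ and $F=P_{t-s}f$. Two applications of
\eqref{poinc} give $\Var_sF\le s/2t$. The means of $F$ under $p_s(x)$ and
$p_s(\gamma x)$ differ by $P_tf(x)-P_tf(\gamma x)$, and the minimum of these
two measures has mass $1-d_s$. Hence $d_t^2(1-d_s)\le2s/t$. This gives the
first claim. It also shows that $\min(d_t,1-d_t)$ decays like a power of $t$ on
both sides of the time at which $d_t$ crosses $1/2$, which gives the second.
Finally $d_{t+s}\le P_sd_t$, so $d_\infty\le P_sd_\infty$. Both sides have the
same integral, so they are equal.
\end{proof}

The next lemma says that, at small times, the gradients of functions on $Y$ are
already seen by the quotient. It is here that the exponent of the group enters.

\begin{lemma}\label{key}
Let $S=(\Z/p)^k$ act on $Y$. Let $\PP_j/S$ be the partition into $S$-orbits of
cells, and $\Pi_s=\lim_j\Pi_s(\PP_j/S)$. For $u\in D(\Delta)$ and $0<s\le t$,
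\[
\int\langle(1-\Pi_s)\nabla u,\nabla u\rangle\,d\mu\le
C(s/t)^{1/3}\bigl(\|\nabla u\|^2+t\|\Delta u\|^2\bigr).
\]
\end{lemma}
\begin{proof}
Write $[e]^2=\langle(1-\Pi_s)e,e\rangle$. Since $\Pi_s$ is invariant, both
sides split over the characters of $S$. So we may assume that $u$ is complex
and is multiplied by a $p$-th root of unity under each element of $S$.

By \eqref{poinc}, the quadratic form $q(v)=\Var_sv/2s-|\nabla P_sv|^2$
satisfies $0\le q(v)\le P_s|\nabla v|^2$. For invariant $v$, \eqref{CR} with
$e=\nabla P_sv$ gives $[\nabla P_sv]^2\le q(v)$. Consequently
\[
[\nabla P_su]^2\le4q(u)+6P_s|\nabla(u-v)|^2\qquad\text{for all invariant }v.
\]
By the spectral theorem, $\int q(u)$ and $\|\nabla(u-P_su)\|^2$ are at most
$2s\|\Delta u\|^2$.

Choose $\Phi\in C_c^\infty(\C;\C)$, invariant under rotation by $2\pi/p$ and
equal to the identity near $1$. At a point $x$ we use $v=z\Phi(u/z)$, with $z$
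close to $u(x)$ and taken from a countable dense set. If $u(x)=0$ we use $v=0$.
Then $|\nabla(u-v)|\le C|\nabla u|$, and $\nabla(u-v)$ vanishes at the points
$y$ with $|u(y)-u(x)|<c|u(y)|$, for some $c=c(p)>0$. Let $\ell>0$. At the
remaining points $y$, either $|u|\le\ell|\nabla u|$ or
$|\nabla u(y)|\le|u(y)-u(x)|/c\ell$. Integrating over $x$, we obtain
\[
\int[\nabla u]^2\le Cs\|\Delta u\|^2+Cs\ell^{-2}\|\nabla u\|^2
+C\int_{|u|\le\ell|\nabla u|}|\nabla u|^2 .
\]
To estimate the last integral, let $u'$ be the real or imaginary part of $u$.
Integrate $\Delta u'$ against the truncation of $u'$ at $\pm2\ell|\nabla u|$.
This gives
\[
\int_{|u'|<2\ell|\nabla u|}|\nabla u'|^2\le
2\ell\|\nabla u\|\bigl(\|\Delta u\|+\E(|\nabla u|)^{1/2}\bigr)
\le4\ell\|\nabla u\|\,\|\Delta u\| .
\]
Now take $\ell=s^{1/3}t^{1/6}$.
\end{proof}

\begin{proposition}\label{rank}
There is $r=r(n,p)$ such that, for every finite group acting on an
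$n$-dimensional diffusion, $H(x)$ has rank at most $r$ for almost every $x$.
\end{proposition}
\begin{proof}
Restrict to an invariant set of positive measure on which $H(x)$ is constant,
and pass to a subquotient of this group. We may then assume that $S=(\Z/p)^k$
acts and that $d_\infty=0$. We have to bound $k$. Choose subgroups
$S=S_0\supset\dots\supset S_k=1$, each of index $p$ in the preceding one.

Fix $i$ and $j$. For a cell $E$ of $\PP_j/S_i$ let $\bar E\supset E$ be the
cell of $\PP_j/S_{i-1}$. Put $q=q_E$, $\bar q=q_{\bar E}$ and
$\sigma=q/\bar q$. (Chain rules below are justified by adding a constant to
each $q_E$ and letting it tend to zero.) Let $0\le\eta\le1$ be a nonzero smooth
function supported in $(\frac23,\frac34)$. Let $F''=\eta^2$, with $F=0$ on
$[0,\frac23]$. Define
\[
K^i_t=2t\sum_E\bar q\,\eta(\sigma)^2\,\nabla\sigma\otimes\nabla\sigma .
\]
Since $\Pi_t(\PP_j/S_i)-\Pi_t(\PP_j/S_{i-1})
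=2t\sum_E\bar q\,\nabla\sigma\otimes\nabla\sigma/\sigma$, we have
\begin{equation}\label{bessel}
\sum_iK^i_t\le1-\Pi_t(\PP_j/S).
\end{equation}

\emph{Each $K^i$ has definite mass.} The function
$b(t)=\int\sum_E\bar qF(\sigma)\,d\mu$ satisfies
$b'=-\int\tr K^i_t\,d\mu/2t$. By convexity of $F$ it increases with $j$. It
tends to $F(1)$ as $t\to0$, and $b(t)\le C\sum_\gamma\int d_t(\cdot,\gamma)$,
which tends to $0$ as $t\to\infty$. So there is an interval $[t_0,t_1]$,
independent of $i$ and $j$, such that
\begin{equation}\label{mass}
\int_{t_0}^{t_1}\!\int\tr K^i_t\,d\mu\,dt/t\ge F(1).
\end{equation}

\emph{Each $K^i$ is dominated by gradients of regular functions.} Let $U_t$ be
the vector of all the functions $\sqrt{\bar q}\,\eta(\sigma)$ and
$\sqrt{\bar q}\,\eta(\sigma)\sigma$. The product rule gives
\[
K^i_t\le4t\sum_\alpha\nabla U_t^\alpha\otimes\nabla U_t^\alpha .
\]
Let $\omega$ be the sum of $\bar q$ over the cells with
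$\sigma\in[\frac23,\frac34]$. Then $|U|^2\le2\omega$. The components of $U$ are
homogeneous of degree $1/2$ in the solutions $q,\bar q$ of the heat equation.
So Cauchy--Schwarz and \eqref{moment} give
$|(\partial_t-\Delta)U|^2\le C\omega^{1/2}t^{-2}$.

If $\sigma_E\in[\frac23,\frac34]$, then some translate of $E$ in $\bar E$ has
$\sigma\in[\frac1{4p},\frac13]$. Hence
\[
\limsup_j\omega\le C\sum_{\gamma\in S_{i-1}/S_i}
\min\bigl(d_t(\cdot,\gamma),1-d_t(\cdot,\gamma)\bigr),
\]
with $d_t$ computed in $Y/S_i$. By Lemma \ref{zeroone},
$\int_{t_0/2}^{2t_1}\int\omega^{1/2}d\mu\,dt/t\le C$ for large $j$. Every $v$
with compact support in $t$ satisfies
$\int\|\Delta v\|^2dt\le\int\|(\partial_t-\Delta)v\|^2dt$. Apply this to
$\sqrt t\,U$ times a cutoff in $\log t$, and use
$\|\nabla U\|^2\le\|U\|\,\|\Delta U\|$. For large $j$ we obtain
\begin{equation}\label{reg}
\int_{t_0}^{t_1}\bigl(\|\nabla U_t\|^2+t\|\Delta U_t\|^2\bigr)\,dt\le C .
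\end{equation}

\emph{Conclusion.} Put $X=\sum_i\int_{t_0}^{t_1}K^i_t\,dt/t$. By
\eqref{bessel}, as $j\to\infty$,
\[
\int\tr X^2\le2\sum_i\iint_{t_0\le s\le t\le t_1}
\int\tr\bigl((1-\Pi_s)K^i_t\bigr)\,d\mu\,\frac{ds}s\frac{dt}t+o(1).
\]
By Lemma \ref{key} and \eqref{reg} this is at most $Ck+o(1)$. On the other hand
$(\tr X)^2\le n\tr X^2$, so \eqref{mass} gives
$\int\tr X^2\ge k^2F(1)^2/n$. Thus $k\le C$.
\end{proof}

\begin{corollary}\label{Psi}
Let $G$ act on an $n$-dimensional diffusion, and let $\eps>0$. There is an
equivariant $\Psi\colon Y\to\R[G]^N$ with $|\Psi|=1$ and $\E(\Psi)<\eps$ such
that, outside a set of measure $\eps$, $D_H(\Psi)\ge3/2$ for all large $H$.
\end{corollary}
\begin{proof}
Take $\Psi=(\sqrt{q_E})_{E\in\PP_j}$ at a time $t>n/\eps$. Then
$|\nabla\Psi|^2=\tr\Pi_t(\PP_j)/8t<\eps$. A large $H$ contains some
$\gamma\notin H(x)$. The measures $p_t(x)$ and $p_t(\gamma x)$ are then
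mutually singular, so $|\gamma\Psi(x)-\Psi(x)|^2\to2$ as $j\to\infty$.
\end{proof}

\section{Almost maximal metrics}\label{limit}

We now prove Proposition \ref{const}. Metrics which almost realize $\beta(a)$
have almost nonnegative weighted Ricci curvature in a weak sense. We extract a
diffusion from them and transplant the map of Corollary \ref{Psi} back to $M$.

Mixing with $\phi_0$ shows that
$\beta(a)\ge\beta(a+\delta)\ge\beta(a)-\delta\sup|d\phi_0|^2_{g_0}$. Suppose
that $\beta$ is not constant. Then it is finite and Lipschitz, and its
derivative is negative at some $a>0$. So for some $\kappa>0$ and all small
$\delta>0$,
\begin{equation}\label{drop}
\beta(a+\delta)\le\beta(a)-\kappa\delta .
\end{equation}

Let $y_1,\dots,y_b$ be the coordinates of an embedding of $M$, and let
$U_1,U_2,\dots$ be indeterminates. Choose a sequence of pairs $(\tau_i,F_i)$,
where $\tau_i>0$ is rational and $F_i$ is either one of the $y_l$ or a rational
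polynomial in $U_1,\dots,U_{i-1}$. We arrange that every such pair occurs. In
the limit, $U_i$ will be the resolvent $(1-\tau_i\Delta)^{-1}F_i$.

In Steps 1--3 we fix $k$ and let $\delta\to0$. Constants $C$ may depend on $k$
but not on $\delta$. Constants $C_i$ depend on neither.

\medskip\noindent\emph{Step 1: approximate resolvents.}
Choose $g\ge g_0$, $m$ and an admissible $\phi_*$ with
$R(g,m)-a|d\phi_*|^2\ge\beta(a)-\kappa\delta/4$. Put $g^0=g$. For
$i=1,\dots,k$ let $f_i=F_i(u_1,\dots,u_{i-1})$, and apply Lemma \ref{graph} to
$g^{i-1}$ with
\[
L=L_i=c_i\delta^{-1/2},\qquad h=(u-f_i)/(\tau_iL_i).
\]
Call the results $u_i,\xi_i,A_i,g^i$. The maximum principle gives
$|u_i|\le C_i$. Hence
$|df_i|^2_{g^{i-1}}\le C_i(1+\sum_{l<i}|du_l|^2_{g^l})$. By \eqref{gain}, the
$i$-th step increases $R$ by at least
\[
|A_i|^2_{g^i}+\frac{\delta}{\tau_ic_i^2}
\bigl(|du_i|^2_{g^i}-|df_i|^2_{g^{i-1}}\bigr).
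\]
Choose the constants $c_1\ll c_2\ll\cdots$ to grow so fast that the negative
terms add up to at most $\kappa\delta/4$ plus half of the positive ones. With
$\Omega=\sum_i(|du_i|^2_{g^i}+\delta^{-1}|A_i|^2_{g^i})$ we get
\[
R(g^k,m)-a|d\phi_*|^2_{g^k}\ge\beta(a)-\kappa\delta/2+\delta\Omega/C .
\]
From now on norms, gradients, $\Ric_m$ and $\Delta=\Delta_m$ refer to $g^k$.

\medskip\noindent\emph{Step 2: minimax.}
Let $B$ be as in Lemma \ref{linear} and let $\phi$ be admissible. Insert the
metric $g'$ of that lemma, and the mixture of $\phi_*$ and $\phi$ with weights
proportional to $a$ and $\delta$, into the definition of $\beta(a+\delta)$. By
\eqref{drop}, the lowest eigenvalue of $-\Delta+Z$ is at most
$-\kappa\delta/2$, where
\[
Z=\delta\Omega/C-Z_B-\delta|d\phi|^2 .
\]
A convex combination of such potentials is dominated by another one. Given
finitely many of them, maximize the lowest eigenvalue over their convex hull.
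This eigenvalue is simple, hence differentiable. So the normalized
eigenfunction $w$ at the maximum satisfies
\begin{equation}\label{minimax}
\int(|dw|^2+Zw^2)\,dm\le-\kappa\delta/2
\end{equation}
for each of the given potentials. By weak compactness in $H^1$, a single
$w\in H^1$ with $\int w^2dm=1$ satisfies \eqref{minimax} for all $B$ and
$\phi$. Put $\nu=w^2m$. Taking $B=0$ gives
\begin{equation}\label{lower}
\int|d\phi|^2d\nu\ge\kappa/2\qquad\text{for every admissible }\phi .
\end{equation}
Taking $\phi=\phi_0$ gives
\begin{equation}\label{almost}
\int|dw|^2dm\le C\delta,\qquad\int\Omega\,d\nu\le C,\qquad
\int Z_B\,d\nu\ge-C\delta .
\end{equation}

\medskip\noindent\emph{Step 3: the Bochner inequality.}
Put $q=(1+\sum_i|du_i|^2)^{1/2}$, and let $1\le K\le\delta^{-1/10}$. On
$\{q\le2K\}$ the metrics $g^i$ agree up to a factor $1+O(K^2\delta)$. The
connections of $g^l$ and $g^{l-1}$ differ by $A_l\otimes\xi_l$. So on this set
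the Hessians of all $u_i$, for any of the metrics, are $O(\sqrt\Omega)$.
Moreover $(g^k)^{-1}=(g^{i-1})^{-1}-\sum_{l\ge i}\xi_l\otimes\xi_l$, and
therefore
\[
\nabla u_i=L_i\xi_i+\sum_{l\ge i}b_l\xi_l,\qquad
|b_l|\le CK^2\sqrt\delta,\qquad|db_l|\le CK\sqrt{\delta\Omega}.
\]
Explicitly, $b_l=-\xi_l(u_i)$ for $l>i$, and $b_i$ contains the additional
term $(L_i^2+|du_i|^2_{g^{i-1}})^{1/2}-L_i$. Since
$|\xi_l|\le CK\sqrt\delta$ and $|\dv_m\xi_l|\le C\sqrt\delta$, it follows that
\[
|\Delta u_i-(u_i-f_i)/\tau_i|\le CK^2\delta(1+\sqrt\Omega)
\qquad\text{on }\{q\le2K\}.
\]

By \eqref{almost} and the pigeonhole principle there is
$K\in[\delta^{-1/20},\delta^{-1/10}]$ with
$\int_{K\le q\le2K}\Omega\,d\nu=o(1)$. Let $\chi$ be a cutoff function of
$q/K$, equal to $1$ for $q\le K$ and to $0$ for $q\ge2K$. Put
$\mu=\chi^2\nu$. Then
\begin{equation}\label{cutoff}
\nu\{\chi<1\}=o(1),\qquad
K^2\int|d\chi|^2d\nu+K^2\int|d(\chi w)|^2dm=o(1).
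\end{equation}
The terms in which a derivative falls on $\chi w$ are therefore $o(1)$ in the
integrations by parts below.

Write $u,f,\tau$ for $u_i,f_i,\tau_i$, and $\|\cdot\|$ for the norm of
$L^2(\mu)$. We have shown, uniformly in smooth $\zeta$, that
\begin{equation}\label{eqn}
\|\Delta u-(u-f)/\tau\|=o(1),\qquad
\int(\zeta\Delta u+\nabla\zeta\cdot\nabla u)\,d\mu=o(1)\|\zeta\| .
\end{equation}
Let $0\le\zeta\le1$ and $\|\nabla\zeta\|\le C$, and insert
$B=\sqrt\delta\,\chi^2\zeta\,\nabla u\otimes\nabla u$ into \eqref{almost}. The
quadratic terms of $Z_B$ have integral at most $C\delta K^4$. Thus
\begin{equation}\label{ric}
\int\zeta\Ric_m(\nabla u,\nabla u)\,d\mu\ge-C\sqrt\delta K^4=o(1).
\end{equation}
With $\zeta=1$, Bochner's formula gives
$\|\nabla^2u\|^2\le\|\Delta u\|^2+o(1)$. Integrating
$\dv_m(u|\nabla u|^2\nabla u)$ against $\mu$ then bounds $\nabla u$ in $L^4$,
since $u$ is bounded. So for small $\delta$,
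\begin{equation}\label{bounds}
\|\nabla^2u_i\|^2+\int|\nabla u_i|^4d\mu\le C_i .
\end{equation}

For $\Lambda=(1+|\nabla u|^2)^{1/2}$, Bochner's formula gives
$\Lambda\Delta\Lambda\ge\nabla u\cdot\nabla\Delta u+\Ric_m(\nabla u,\nabla u)$.
Integrate this against $(\zeta/\Lambda)\mu$, and apply \eqref{ric} to
$\zeta/\Lambda$. By \eqref{eqn} and an integration by parts, we may replace
$\Delta u$ by $(u-f)/\tau$. Uniformly for $0\le\zeta\le1$ with
$\|\nabla\zeta\|\le1$, the result is
\begin{equation}\label{kato}
\int(\zeta\Lambda+\tau\nabla\zeta\cdot\nabla\Lambda)\,d\mu\le
\int\zeta(1+|\nabla f|)\,d\mu+o(1).
\end{equation}

\medskip\noindent\emph{Step 4: the limit.}
For each $k$ choose $\delta$ so small that \eqref{bounds} holds and all the
terms $o(1)$ above are at most $1/k$. Consider the joint law, under $\mu$, of
the point of $M$, the $u_i$ and the $\nabla u_i\cdot\nabla u_l$. Along a
subsequence $k\to\infty$ it converges to a probability measure on
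$\bar Y=M\times\R^{\mathbb N}$. Call the coordinates $U_i$ and
$\Gamma(U_i,U_l)$. By \eqref{bounds}, integrals of continuous expressions of at
most cubic growth in the gradients converge.

Let $\A$ be the algebra of polynomials in the $U_i$. Extend $\Gamma$ and
$\Delta U_i=(U_i-F_i)/\tau_i$ to $\A$ by the product rules. These functions lie
in $L^2(\bar Y)$, and $\int v\Delta u=-\int\Gamma(u,v)$ by \eqref{eqn}.

We claim that $\A$ is dense in $L^2(\bar Y)$. Its closure $\bar\A$ is the
$L^2$-space of a sub-$\sigma$-algebra, so it suffices to show that it contains
all coordinates. Let $U$ belong to the pair $(\tau,F)$.
\begin{itemize}
\item If $F=y_l$, then \eqref{eqn} with $\zeta=u-f$ gives
$\|U-F\|^2\le\tau\sup|dy_l|_{g_0}^2$. So $y_l\in\bar\A$.
\item If $F\in\A$, then
$\int\Gamma(U-F,U-F)=\tau\int\Delta U(\Delta F-\Delta U)$. Hence
$\|\Delta U\|\le\|\Delta F\|$, and the left side is $O(\tau)$. Let $\zeta$ be a
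compactly supported smooth function of the $y_l$ and of all $U_i$ and
$\Gamma(U_i,U_l)$ with indices below some bound. Along the sequence,
$\|\nabla\zeta\|$ is bounded by \eqref{bounds}. So \eqref{eqn} gives
$\int\zeta\Delta(U-F)=O(\sqrt\tau)$. Thus $\Delta F$ is the weak limit of
$\Delta U\in\A$ as $\tau\to0$, and $\Delta F\in\bar\A$.
\end{itemize}
The claim follows, as $2\Gamma(u,v)=\Delta(uv)-u\Delta v-v\Delta u$.

So $\Delta$ is a well defined symmetric nonpositive operator on $\A$. The range
of $1-\Delta$ is dense, so $\Delta$ is essentially self-adjoint. Its resolvents
$J_\tau=(1-\tau\Delta)^{-1}$ satisfy $J_{\tau_i}F_i=U_i$. The chain rule for
polynomials shows that the closure $\E$ of $\int\Gamma$ is a strongly local
Dirichlet form. All Gram matrices of $\Gamma$ have rank at most $n$, since this
is a closed condition. By the Gram--Schmidt process we can therefore write
$\Gamma(u,v)=\nabla u\cdot\nabla v$ with $\nabla u\in L^2(\bar Y;\R^n)$.

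Let $\Lambda=(1+|\nabla U_i|^2)^{1/2}$. By \eqref{eqn} and \eqref{bounds},
$|\int\Lambda\Delta\zeta|\le C_i\E(\zeta)^{1/2}$ for $\zeta\in\A$, so
$\Lambda\in D(\E)$. Suppose $F_i\in\A$. For squares $\zeta$ of elements of
$\A$, \eqref{eqn} and \eqref{kato} give in the limit
\[
\int\zeta\Lambda+\tau_i\E(\zeta,\Lambda)\le\int\zeta(1+|\nabla F_i|).
\]
Such squares are dense in the positive cone of $D(\E)$. Hence
$\Lambda\le1+J_{\tau_i}|\nabla F_i|$. Scaling $F_i$ removes the constant, and
by density
\begin{equation}\label{res}
|\nabla J_\tau u|\le J_\tau|\nabla u|\qquad(u\in D(\E),\ \tau>0).
\end{equation}
For $F_i=y_l$ the same argument gives
$|\nabla J_\tau y_l|\le1+\sup|dy_l|_{g_0}$ for all $\tau$. So smooth functions
on $M$ belong to $D(\E)$ and have bounded gradient. We use them as cutoff
functions.

\medskip\noindent\emph{Step 5: the cover.}
Let $Y=\bar Y\times_M\tilde M$. The measure, the form and the gradient lift to
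$Y$ sheet by sheet, and $G$ acts. We check \eqref{BE}. Let $\tilde J_\tau$ be
the resolvent on $Y$, and let $u$ be in the domain of the lifted form. Let
$\zeta$ be a cutoff function supported in one sheet and equal to $1$ on an open
set $O$. Identify the sheet with its image. Both
$\tilde J_\tau u-J_\tau(\zeta u)$ and
$\tilde J_\tau|\nabla u|-J_\tau|\nabla(\zeta u)|$ solve $z=\tau\Delta z$ over
$O$. Hence, for cutoff functions $\theta$ supported in $O$,
\[
\int\theta^2(z^2+\tau|\nabla z|^2)\le4\tau\int z^2|\nabla\theta|^2 .
\]
Five iterations show that both differences are $O(\tau^2)\|u\|_{W^{1,2}}$ in
$W^{1,2}$ over any $O'\Subset O$. With \eqref{res} this gives
\[
|\nabla\tilde J_\tau u|\le\tilde J_\tau|\nabla u|+e,\qquad
\|e\|\le C\tau^2\|u\|_{W^{1,2}} .
\]
Iterate $l$ times with $\tau=t/l$ and let $l\to\infty$. This proves \eqref{BE},
so $Y$ is an $n$-dimensional diffusion.

\medskip\noindent\emph{Step 6: the contradiction.}
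Here constants $C$ depend only on $g_0$ and the bundle. Take $\Psi$ from
Corollary \ref{Psi}. On one sheet over a neighborhood of the support of
$\zeta_\alpha$, approximate $\Psi$ in $W^{1,2}$ by a vector $v_\alpha$ of
elements of $\A$. Substitute the functions $u_i$ of stage $k$ for the $U_i$,
extend equivariantly, and put $\Psi_k=\sum_\alpha\zeta_\alpha^2v_\alpha$. This
is a smooth equivariant map on $\tilde M$. The terms of $d\Psi_k$ which contain
$d\zeta_\alpha$ involve only the differences $v_\alpha-v_{\alpha'}$, because
$\sum d(\zeta_\alpha^2)=0$.

Choose a smooth invariant $C$-Lipschitz function
$\theta\colon\R[G]^N\to[0,1]$. We require that $\theta=1$ on the unit vectors
with $D_H\ge3/2$ for all large $H$, and that $|v|\le2$ and $D_H(v)\ge1$ for all
large $H$ on its support. If the approximations $v_\alpha$ are close enough,
then
\[
\limsup_k\int\bigl(|d\Psi_k|^2+(1-\theta(\Psi_k))^2\bigr)\,d\mu\le C\eps .
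\]
Put $\vartheta=\frac\pi2\chi\,\theta(\Psi_k)$. The map
$\phi=(\sin\vartheta\cdot\Psi_k,\ \cos\vartheta\cdot\phi_0)$ is admissible, and
\[
|d\phi|^2\le C\chi^2\bigl(|d\Psi_k|^2+(1-\theta(\Psi_k))^2\bigr)
+C|d\chi|^2+C(1-\chi)^2 .
\]
By \eqref{cutoff}, $\limsup_k\int|d\phi|^2d\nu\le C\eps$. For small $\eps$ this
contradicts \eqref{lower}. Proposition \ref{const} follows, and with it
Theorems \ref{cover} and \ref{main}.\qed

\section{Acknowledgements}

The plan of doing surgery on a product which represents a torsion class is
Schick's \cite{Sch}. The functional $\int R(g,m)\,dm$ is Perelman's \cite{Per}.
Lemma \ref{graph} is a weighted form of Schoen and Yau's use of Jang's equation
\cite{SY}. Stretching a metric by successive graphs, one coordinate at a time,
appears in \cite{OA1,OA2,MWXYZ}. Proposition \ref{rank} is an analogue, with a
different proof, of the bound of Kapovitch and Wilking \cite{KW} for the number
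of generators of the fundamental group under a lower Ricci bound. The bound for
the Fisher matrix is a form of the reverse Poincar\'e inequality of Bakry and
Ledoux (see \cite{BGL}); compare its use by Bamler \cite{Bam}. The group $Q$ is
a variant of the examples of Saltman \cite{Sal} and Bogomolov \cite{Bog} of
groups with a nontrivial unramified Brauer class.

\end{document}
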